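\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}      \newtheorem{theo}{Theorem}[section]
                          \newtheorem{pro}[theo]{Proposition}
                          \newtheorem{lem}[theo]{Lemma}
                          \newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition} \newtheorem{exa}{Example}[section]
                          \newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}     \newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand\bbr{\mathbb{R}}
\newcommand\bbz{\mathbb{Z}}
\newcommand\bbc{\mathbb{C}}
\newcommand\phin{\phi^{(n)}}
\newcommand\Phin{\Phi^{(n)}}
\newcommand\fn{\mathfrak n}
\newcommand\fm{\mathfrak m}
\newcommand\cJ{\mathcal J}
\newcommand\cA{\mathcal A}
\newcommand\eps{\epsilon}
\newcommand\tp{\mathsf T}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\LIM}{LIM}

\begin{document}

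\title{Stability of convolution powers of complex functions\\ on groups of polynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A finitely supported complex function on a group is stable if its convolution powers are bounded in $\ell^1$. The stable functions on $\bbz$ were determined by Thom\'ee. This paper determines the stable aperiodic functions on every group of polynomial growth. They are those whose principal part, a differential operator on a graded nilpotent group, satisfies a Rockland condition. For aperiodic functions, stability alone forces generalized Gaussian bounds and a local limit theorem. No positivity, symmetry or centering is assumed. On nilpotent groups the criterion extends to matrix valued functions with finitely many simple peripheral eigenvalues in finite dimensional representations.
\end{abstract}

\section{Introduction}\label{sec-int}

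Let $\phi$ be a finitely supported complex function on a countable group $\Gamma$, with convolution powers
$$\phin(x)=\sum_y\phi^{(n-1)}(y)\phi(y^{-1}x).$$
Call $\phi$ \emph{stable} if $\sup_n\sum_x|\phin(x)|<\infty$. This paper is about the following question. Which functions on a non-commutative group are stable, and what do their powers look like?

Probability measures are stable for a trivial reason. On groups of polynomial growth their powers are well understood \cite{Alex,BB,HSC}. For functions that change sign, the model result concerns $\Gamma=\bbz$. Suppose that $\sum\phi=1$ and that $\hat\phi(\theta)=\sum\phi(x)e^{ix\theta}$ satisfies
\begin{equation}\label{Z1}
|\hat\phi(\theta)|<1\qquad\text{for }0<|\theta|\le\pi .
\end{equation}
Thom\'ee \cite{Th} proved that $\phi$ is then stable if and only if
\begin{equation}\label{Z2}
\hat\phi(\theta)=e^{i\alpha\theta-\gamma\theta^\nu(1+o(1))}\quad\text{as }\theta\to0,\qquad
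\alpha\text{ real},\ \nu\text{ even},\ \re\gamma>0 .
\end{equation}
Under the same conditions, Diaconis and Saloff-Coste \cite{DSC} obtained a local limit theorem and the bound
\begin{equation}\label{Z3}
|\phin(x)|\le Cn^{-1/\nu}\exp\left(-c\,\big(|x-\alpha n|/n^{1/\nu}\big)^{\nu/(\nu-1)}\right).
\end{equation}
They raise the problem of finding what should replace \eqref{Z1}--\eqref{Z2} on a non-commutative group, where there is no Fourier transform to expand. We solve this problem for groups of polynomial growth.

The answer has to be of a new kind. Consider the Heisenberg group with generators $a,b$ and central commutator $c$. Let $\delta$ be the point mass at the identity and set
\begin{equation}\label{heis}
\begin{gathered}
L=4\delta-\delta_a-\delta_{a^{-1}}-\delta_b-\delta_{b^{-1}},\qquad J=\tfrac1{2i}(\delta_c-\delta_{c^{-1}}),\\
\phi_\beta=\delta-\tfrac1{600}\left[(\beta L-J)^{(2)}+L^{(3)}\right],\qquad 0<\beta\le1 .
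\end{gathered}
\end{equation}
Each $\phi_\beta$ is a self-adjoint contraction on $\ell^2$, and its image on the abelianization $\bbz^2$ is stable. We will see that \emph{$\phi_\beta$ is stable if and only if $1/\beta$ is not an odd integer}. So stability cannot be described by finitely many polynomial inequalities on the moments.

The substitute for \eqref{Z1} is the obvious one. For a unitary representation $\pi$, put $\pi(\phi)=\sum\phi(x)\pi(x)$. A function with $\sum\phi=1$ is \emph{aperiodic} if
\begin{equation}\label{aper}
\begin{gathered}
\pi(\phi)\text{ has no eigenvalue of modulus }\ge1\\
\text{for any non-trivial irreducible unitary representation }\pi .
\end{gathered}
\end{equation}

To describe the substitute for \eqref{Z2}, let $\Gamma$ be infinite, finitely generated and of polynomial growth. By the theorems of Gromov \cite{Gr} and Malcev, a normal subgroup $\Gamma_0$ of finite index is a lattice in a simply connected nilpotent Lie group with Lie algebra $\fn$. Fix coset representatives $s_1=e,s_2,\dots,s_q$, and put $\log(xs_j)=\log x\in\fn$ for $x\in\Gamma_0$. A \emph{system of weights} consists of a drift $Y\in\fn$, a basis $X_1,\dots,X_d$ of $\fn$, and positive rational numbers $w_1,\dots,w_d$ compatible with the bracket (Section \ref{sec-weights}). Given such a system, write $\log x-nY=\sum x_iX_i$ and set
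$$D=\sum_{i=1}^d w_i,\qquad \frac1\nu=\min_{1\le i\le d}w_i,\qquad \|x\|_n=\frac1n\max_{1\le i\le d}|x_i|^{1/w_i}.$$
The weights contract space and time together to a graded nilpotent group $G$. If the moments of $\phi$ of weighted degree less than $1$ vanish, those of degree $1$ define a left-invariant differential operator $P$ on $G$, the \emph{principal part} of $\phi$. (When $\Gamma\ne\Gamma_0$ the moments must first be corrected.) We say that $\phi$ is of \emph{Rockland type} if the weights can be chosen so that neither $P$ nor its transpose has an eigenvalue in $[0,\infty)$ in a non-trivial irreducible unitary representation of $G$. Precise definitions are in Section \ref{sec-cond}. On $\bbz$ the symbol of $P$ is $i\omega-\gamma\xi^\nu$, and the condition is \eqref{Z2}.

\begin{theo}\label{main}
Let $\Gamma$ be an infinite, finitely generated group of polynomial growth. Let $\phi$ be a finitely supported complex function on $\Gamma$ with $\sum\phi=1$ that satisfies \eqref{aper}. The following are equivalent.
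\begin{enumerate}
\item $\phi$ is stable.
\item $\phi$ is of Rockland type.
\item There are a system of weights with $\nu>1$ and constants $C,c>0$ such that, for all $x\in\Gamma$ and $n\ge1$,
\begin{equation}\label{gauss}
|\phin(x)|\le Cn^{-D}\exp\left(-c\,\|x\|_n^{1/(\nu-1)}\right).
\end{equation}
\end{enumerate}
Further, any system of weights for which the Rockland condition holds can be used in \eqref{gauss}. For such a system, $\nu$ is an even integer and there is a non-zero Schwartz function $H$ on $\bbr^d$ such that
\begin{equation}\label{llt}
\phin(x)=n^{-D}H\left(\frac{x_1}{n^{w_1}},\dots,\frac{x_d}{n^{w_d}}\right)+\mathcal E_n(x),\qquad
\|\mathcal E_n\|_1+n^D\|\mathcal E_n\|_\infty\to0 .
\end{equation}
\end{theo}

On $\bbz$, \eqref{gauss} is \eqref{Z3}. The theorem also answers, for these groups, the question of \cite{DSC} about the role of positivity. In the local limit theorem and the Gaussian upper bound, positivity is needed only to keep the $\ell^1$ norms bounded. That one property already produces the scaling, a smooth limit and the off-diagonal decay.

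Aperiodicity can be moved from the hypothesis into the conclusion.

\begin{cor}\label{cor}
Let $\Gamma$ be as in {\em Theorem \ref{main}} and let $\phi$ be any finitely supported function with $\sum\phi=1$. Then $\phi$ is stable and satisfies $\|\phin*(\delta_x-\delta)\|_1\to0$ for all $x\in\Gamma$ if and only if it is aperiodic and of Rockland type.
\end{cor}

The paper is organized as follows. Section \ref{sec-cond} defines the principal part, states a more general stability theorem that allows matrix values and several peripheral eigenvalues, and works out examples. Section \ref{sec-nec} proves that stability implies the Rockland condition. The weights are found by minimizing $D$, and the main point is that a finite complex measure can solve the limiting equation only in the Rockland case. Section \ref{sec-bounds} proves the converse, together with \eqref{gauss} and \eqref{llt}. There, Wiener's lemma takes the place of a partition of unity in frequency. Section \ref{sec-hist} discusses earlier work and the cases that remain open.

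\section{The conditions of Thom\'ee and Rockland}\label{sec-cond}

Until Section \ref{sec-poly}, $\Gamma$ is a lattice in a simply connected nilpotent Lie group $N$ of dimension $d\ge1$, with Lie algebra $\fn$.

\subsection{Weights}\label{sec-weights}

We treat time as one more coordinate. Let $M=N\times\bbr$, let $t:M\to\bbr$ be the second projection, and put $\Lambda=\Gamma\times\bbz$ and $\Lambda_+=\Lambda\cap\{t\ge0\}$. The exponential map identifies $M$ with its Lie algebra $\fm=\fn\oplus\bbr S$, where $t(S)=1$. Thus $e=0$, $g^{-1}=-g$, and Lebesgue measure is a Haar measure. For a function $F$ on $\Lambda$, its \emph{slices} are the functions $F_n=F(\cdot,n)$ on $\Gamma$.

A \emph{system of weights} is a vector $X_0=S+Y$ with $Y\in\fn$, a basis $X_1,\dots,X_d$ of $\fn$, and positive rationals $w_0=1,w_1,\dots,w_d$ such that
\begin{equation}\label{W}
[X_i,X_j]\in\operatorname{span}\{X_k: w_k\ge w_i+w_j\},\qquad 0\le i,j\le d .
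\end{equation}
Let $x_0=t,x_1,\dots,x_d$ be the dual coordinates. The monomial $x^\alpha$ has \emph{degree} $w\cdot\alpha$. Let $1/\eps$ be a common denominator of the weights, let $Q=D+1$, and set
$$\tau_r g=\sum_{i=0}^d r^{w_i}x_i(g)X_i,\qquad |g|=\max_{0\le i\le d}|x_i(g)|^{1/w_i},\qquad B_R=\{|g|\le R\}.$$
For $R\ge1$ put $g\circ_Rh=\tau_{1/R}(\tau_Rg\cdot\tau_Rh)$. By the Campbell--Hausdorff formula and \eqref{W}, this is a polynomial in $(g,h)$ whose coefficients are polynomials in $R^{-\eps}$. So it converges to a group law $\circ$ as $R\to\infty$. We write $G=(\fm,\circ)$. The brackets of $G$ are obtained from those of $\fm$ by keeping only the terms with $w_k=w_i+w_j$. The $\tau_r$ are automorphisms of $G$, and $t$ is a homomorphism on $G$.

Let $\kappa$ be the covolume of $\Gamma$ in the coordinates $x_1,\dots,x_d$. For $R\ge1$, $n\in\bbz$ and $f\in C_c(\fm)$, we have
\begin{gather}
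B_RB_R\subset B_{CR},\qquad \#\{g\in\Lambda\cap B_R:t(g)=n\}\le CR^D,\label{count}\\
\lim_{R\to\infty}\kappa R^{-Q}\sum_{g\in\Lambda}f(\tau_{1/R}g)=\int f .\label{riemann}
\end{gather}
The inclusion holds because the coefficients of $\circ_R$ are bounded. Let $\Omega$ be a bounded fundamental domain for $\Gamma$ in $N$. The sets $g\Omega$, for $g$ as in \eqref{count}, are disjoint subsets of $B_{CR}\cap\{t=n\}$ of measure $\kappa$, which gives the count. For \eqref{riemann}, tile $M$ by the translates of $\Omega\times[0,1)$. After dilation by $\tau_{1/R}$, the tiles that meet a fixed compact set have diameters tending to $0$.

Let $\rho$ be a linear functional on the polynomials on $\fm$, for instance a finitely supported function acting by $\rho(f)=\sum\rho(g)f(g)$. We say that $\rho$ has \emph{order at least $a$} if $\rho(x^\alpha)=0$ whenever $w\cdot\alpha<a$. In that case its \emph{part of order $a$} is the left-invariant operator on $G$ given by
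$$P_\rho f(g)=\sum_{w\cdot\alpha=a}\frac{\rho(x^\alpha)}{\alpha!}\,\partial_h^\alpha f(g\circ h)\Big|_{h=0}.$$
It is homogeneous of degree $a$.

The polynomial $x^\alpha(gh)$ is $x^\alpha(g\circ h)$ plus terms of lower total degree. Hence orders add under convolution, and the corresponding operators multiply. The function $\check\rho(g)=\rho(g^{-1})$ has the same order as $\rho$, and $P_{\check\rho}$ is the transpose $P_\rho^{\tp}$ with respect to Lebesgue measure. This is because $\partial^\alpha_h$ produces a symmetrized product of $|\alpha|$ left-invariant vector fields.

\begin{lem}\label{cons}
Let $\rho$ be finitely supported and of order at least $a\in\eps\bbz$, $a\ge0$. Let $f$ be smooth near a compact set. Then, uniformly for $g$ in that set,
$$R^a\sum_h\rho(h)f(g\circ_R\tau_{1/R}h)=P_\rho f(g)+O(R^{-\eps})\qquad\text{as }R\to\infty.$$
\end{lem}

\begin{proof}
For $h$ near $0$, the $h$-derivatives of $f(g\circ_Rh)$ are bounded uniformly in $R$, and differ from those of $f(g\circ h)$ by $O(R^{-\eps})$. Take the Taylor expansion at $h=0$ to an order high enough that the remainder at $\tau_{1/R}h$ is $O(R^{-a-\eps})$. The monomial $x^\alpha$ contributes $R^{-w\cdot\alpha}\rho(x^\alpha)$ times its Taylor coefficient, and this vanishes if $w\cdot\alpha<a$.
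\end{proof}

\subsection{The principal part}\label{sec-pp}

Let $\Phi$ be a finitely supported function on $\Gamma$ with values in the $q\times q$ matrices. Write $\|\Phi\|_1=\sum\|\Phi(x)\|$, with the operator norm, and call $\Phi$ stable if $\sup_n\|\Phin\|_1<\infty$. Let $\Psi$ be the function on $\Lambda_+$ with $\Psi_1=\Phi$ and all other slices zero.

In this subsection we assume that $1$ is an algebraically simple eigenvalue of $\sum\Phi$. If $q=1$, the functional we need is just $\sigma=\Psi-\delta$. In general it is a Schur complement.

Let $\cJ$ be the ideal of finitely supported functions on $\Lambda_+$ with sum zero. For any system of weights, the elements of $\cJ^k$ have order at least $k\eps$. Systems of weights exist, since the lower central series provides one. So every polynomial is annihilated by $\cJ^k$ for large $k$.

After conjugating $\Phi$ by a constant matrix, we may assume that $\sum\Phi$ is block diagonal with first block the number $1$. Write
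$$\Psi-\delta I=\begin{pmatrix}a&b\\ c&\Delta\end{pmatrix}.$$
The entries of $a,b,c$ are in $\cJ$, and the matrix $\Delta^\circ=\sum\Delta$ is invertible. The entries of $\mathcal N=\delta I-(\Delta^\circ)^{-1}\Delta$ are in $\cJ$. Put $\Delta_k=\sum_{j<k}\mathcal N^{(j)}(\Delta^\circ)^{-1}$. This is a two-sided inverse of $\Delta$ modulo $\cJ^k$. Set
$$\sigma_k=a-b*\Delta_k*c,\qquad V=\begin{pmatrix}\delta\\-\Delta_k*c\end{pmatrix},\qquad W=(\delta,\,-b*\Delta_k).$$
Then
\begin{equation}\label{VW}
(\Psi-\delta I)*V=\begin{pmatrix}\sigma_k\\ \rho\end{pmatrix},\qquad W*(\Psi-\delta I)=(\sigma_k,\ \rho'),
\end{equation}
where $\rho$ and $\rho'$ have entries in $\cJ^k$. Since $\sigma_{k+1}-\sigma_k\in\cJ^k$, for each polynomial $f$ the number $\sigma_k(f)$ is eventually constant. Call it $\sigma(f)$. We have $\sigma(1)=0$. We also have $\sigma(t)=1$, because $\cJ^2$ annihilates $t$.

\begin{defi}\label{def}
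A system of weights is \emph{adapted} to $\Phi$ if $\sigma$ has order at least $1$. The part of order $1$, $P=P_\sigma$, is then the \emph{principal part} of $\Phi$.

The operator $P$ is \emph{degenerate} if it commutes with multiplication by some non-zero homomorphism $y:G\to\bbr$ that is homogeneous under the dilations.

It satisfies the \emph{Rockland condition} if $d\pi(P)-\lambda$ and $d\pi(P^{\tp})-\lambda$ are injective on smooth vectors, for every $\lambda\ge0$ and every non-trivial irreducible unitary representation $\pi$ of $G$.

Finally, $\Phi$ is of \emph{Rockland type} if its principal part satisfies the Rockland condition for some adapted system of weights.
\end{defi}

Whenever adapted weights are given, we fix $k>1/\eps$. Then $\sigma_k$ has order at least $1$, with part of order $1$ equal to $P$, and $\rho,\rho'$ have order at least $1+\eps$.

The only monomial of degree $1$ that contains $t$ is $t$ itself. Since $\sigma(t)=1$, it follows that
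\begin{equation}\label{Pt}
[P,t]=1,\qquad [P^{\tp},t]=-1 .
\end{equation}

\begin{rem}
The Rockland condition forces $\nu$ to be an even integer. Indeed, a coordinate $x_i$, $i\ge1$, of least weight $1/\nu$ is a homomorphism on $G$. On the character $e^{i(\omega t+\xi x_i)}$, the operator $P$ acts by $i\omega-\gamma\xi^\nu$ for some $\gamma\in\bbc$ if $\nu$ is an integer, and by $i\omega$ otherwise. This avoids $[0,\infty)$ for all $(\omega,\xi)\neq0$ only if $\nu$ is even and $\re\gamma>0$.
\end{rem}

\subsection{A stability theorem}

Now let $\Phi$ be any finitely supported matrix valued function on $\Gamma$. A \emph{peripheral pair} $(\pi,\lambda)$ consists of an irreducible unitary representation $\pi$ of $\Gamma$, taken up to equivalence, and an eigenvalue $\lambda$ of $\pi(\Phi)=\sum\pi(x)\otimes\Phi(x)$ with $|\lambda|\ge1$. When $\pi$ is finite dimensional, put
$$\Phi_{\pi,\lambda}(x)=\lambda^{-1}\pi(x)\otimes\Phi(x).$$

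\begin{theo}\label{th-stab}
Assume that $\Phi$ has finitely many peripheral pairs, and that for each of them $\pi$ is finite dimensional and $\lambda$ is algebraically simple. Then $\Phi$ is stable if and only if, for every peripheral pair, $|\lambda|=1$ and $\Phi_{\pi,\lambda}$ is of Rockland type.

Further, each $\Phi_{\pi,\lambda}$ has adapted weights for which the principal part is non-degenerate. If $\Phi$ is stable, every non-degenerate principal part satisfies the Rockland condition.
\end{theo}

\begin{rem}
The second part makes the criterion usable. There is no need to search through all systems of weights, since any one that gives a non-degenerate principal part decides the matter. For $\Gamma=\bbz$ and $q=1$, the first part is Thom\'ee's theorem for functions supported on more than one point.
\end{rem}

\subsection{Examples}\label{sec-exa}

Let $\fn$ have basis $X,Y,Z$ with $[X,Y]=Z$ central, and let $a=\exp X$, $b=\exp Y$, $c=\exp Z$. (In this subsection $Y$ is a basis vector, not the drift.) Let $L$ and $J$ be as in \eqref{heis}, and put $\mathcal L=-X^2-Y^2$. In every unitary representation $0\le\pi(L)\le8$, and the kernel of $\pi(L)$ is the space of invariant vectors.

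\begin{exa}
Consider $\phi_\beta$. The operator $\pi(\phi_\beta)$ is self-adjoint with spectrum in $(0,1]$, because $9^2+8^3<600$. An eigenvector with eigenvalue $1$ is killed by $\pi(L)$, so $\phi_\beta$ is aperiodic. Take $X_0=S$ and give $X,Y,Z$ the weights $1/4,1/4,1/2$. Then $G=M$ and
$$P=S-\tfrac1{600}(\beta\mathcal L+iZ)^2 .$$
On characters $P$ acts by $i\omega-\frac{\beta^2}{600}(\xi^2+\eta^2)^2$. This shows that $P$ is non-degenerate and that characters do not violate the Rockland condition.

In the Schr\"odinger representation in which $Z$ acts by $i\zeta\neq0$, the Hermite functions diagonalize $\beta\mathcal L\pm iZ$, with eigenvalues $\beta(2m+1)|\zeta|\mp\zeta$, $m\ge0$. So the Rockland condition fails exactly when $1/\beta$ is an odd integer. By Theorem \ref{th-stab}, these are exactly the unstable values of $\beta$.
\end{exa}

\begin{exa}
Let $\phi=\delta_a*(\delta-8^{-m}L^{(m)})$ with $m\ge1$. This is a smoothing operator of order $2m$ followed by a translation. It is aperiodic, since $\pi(\phi)$ strictly shortens every vector that is not invariant. Take $X_0=S+X$ and give $X,Y,Z$ the weights $\frac1{2m},\frac1{2m},1+\frac1{2m}$. The only bracket that survives in $G$ is $[X_0,Y]=Z$, and
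$$P=X_0-8^{-m}\mathcal L^m$$
is a higher order Kolmogorov operator.

Suppose $d\pi(P)v=\lambda v$ with $\lambda\ge0$ and $v\ne0$. Pairing with $v$ and taking real parts gives $\lambda=0$ and $d\pi(X)v=d\pi(Y)v=0$. Then $d\pi(X_0)v=0$ as well, and $\pi$ is trivial. The same argument applies to $P^{\tp}$. Hence $\phi$ is stable and satisfies \eqref{gauss} and \eqref{llt} with $D=1+3/(2m)$. For $m=1$ this is the exponent $5/2$ of a random walk with drift.
\end{exa}

\section{Necessity of the Rockland condition}\label{sec-nec}

In the first two subsections, $\Phi$ is as in Section \ref{sec-pp}.

\subsection{Choosing the weights}

\begin{pro}\label{pro-weights}
Assume that there is no non-zero homomorphism $y:M\to\bbr$ such that $\sum_g e^{i\xi y(g)}\Psi(g)$ has the eigenvalue $1$ for all small real $\xi$. Then $\Phi$ has adapted weights for which $P$ is non-degenerate.
\end{pro}

\begin{proof}
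Define $X_0\in\fm$ by $\ell(X_0)=\re\sigma(\ell)$ for all real linear forms $\ell$. Then $t(X_0)=1$. Fix a Euclidean structure on $\fn$. Let $\mathcal W$ be the set of pairs formed by an orthonormal basis $X_1,\dots,X_d$ of $\fn$ and \emph{real} numbers $w_1,\dots,w_d\ge0$ that satisfy \eqref{W} and
\begin{equation}\label{mom}
\sigma(x^\alpha)\ne0\ \Longrightarrow\ w\cdot\alpha\ge1 .
\end{equation}
A basis adapted to the lower central series, with the usual integer weights, belongs to $\mathcal W$. Each condition defining $\mathcal W$ has the following form: if a certain continuous function of the basis is non-zero, then a certain non-strict linear inequality holds for $w$. So $\mathcal W$ is closed, and $D=w_1+\dots+w_d$ attains its minimum on $\mathcal W$. Fix a minimizer.

\smallskip\noindent\emph{The weights are positive.} Otherwise the $X_i$ with $w_i>0$ span a proper ideal of $\fm$, by \eqref{W}. The quotient is nilpotent and non-zero. So some non-zero homomorphism $y:M\to\bbr$ is a combination of coordinates of weight $0$. By \eqref{mom}, $\sigma(y^j)=0$ for all $j$.

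Write $\hat F(\xi)=\sum F(g)e^{i\xi y(g)}$. The Schur complement $\hat a-\hat b\,\hat\Delta^{-1}\hat c$ is analytic near $0$ and equals $\hat\sigma_k+O(\xi^k)$ for every $k$. Its Taylor coefficients are therefore $i^j\sigma(y^j)/j!=0$. Thus $\det(\hat\Psi(\xi)-I)=0$ near $0$, contrary to the hypothesis.

\smallskip\noindent\emph{The weights can be taken rational.} Keep the basis, and choose a rational $\eta>0$ below all the weights. On the region $\min_iw_i\ge\eta$, only finitely many of the conditions \eqref{mom} are not automatic. So the admissible $w$ in this region form a rational polyhedron, and $D$ attains its minimum at a vertex. We use this vertex.

\smallskip\noindent\emph{The principal part is non-degenerate.} Suppose that $P$ commutes with a homogeneous homomorphism $y\neq0$ of $G$. If $f$ is a monomial and $yf$ has degree $1$, then
\begin{equation}\label{yf}
\sigma(yf)=P(yf)(e)=y(e)Pf(e)=0 .
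\end{equation}
The linear form $y$ does not involve $t$. This is clear unless $y$ has degree $1$, and in that case $y(X_0)=\re\sigma(y)=0$ by \eqref{yf}. After an orthogonal change among basis vectors of equal weight, and a renumbering, we may assume that $y$ is a multiple of $x_1$.

Now decrease $w_1$ slightly. Since $x_1$ is a homomorphism on $G$, the vector $X_1$ occurs in $[X_i,X_j]$ only when $w_1>w_i+w_j$. So \eqref{W} is preserved. By \eqref{yf}, the inequality in \eqref{mom} is strict whenever $\alpha_1\ge1$. If $w_1$ is reduced by less than half, only the finitely many $\alpha$ with $w\cdot\alpha<2$ need to be checked. So \eqref{mom} is preserved too. This contradicts the minimality of $D$.
\end{proof}

\subsection{A scaling limit}

For a finite complex measure $\mu$ on $G$, let $\mu_s$ be its image under $\tau_s$. We say that $\mu$ is a \emph{self-similar solution} for $P$ if
\begin{equation}\label{eq}
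\int f\,d\mu_s-f(e)=\int_0^s\!\!\int Pf\,d\mu_u\,du\qquad\text{for all }f\in C_c^\infty(G),\ s>0 .
\end{equation}

\begin{pro}\label{pro-limit}
If $\Phi$ is stable then, for any adapted weights, both $P$ and $P^{\tp}$ have self-similar solutions.
\end{pro}

\begin{proof}
Let $\Psi^{(n)}_{1j}$ denote the entries of the first row of $\Psi^{(n)}$. They are bounded in $\ell^1(\Lambda)$. For $f\in C_0(G)$, set
$$F_R(f,s)=\sum_g\Psi_{11}^{(\lfloor sR\rfloor)}(g)f(\tau_{1/R}g),$$
so that $|F_R(f,s)|\le C\|f\|_\infty$. Summing $\Psi^{(m)}*(\Psi-\delta I)*V$ over $m<n$ and using \eqref{VW}, we get
$$\Psi_{11}^{(n)}-\delta+\sum_{j\ge2}\Psi^{(n)}_{1j}*V_j=\sum_{m<n}\Big(\Psi^{(m)}_{11}*\sigma_k+\sum_{j\ge2}\Psi_{1j}^{(m)}*\rho_j\Big).$$
Pair this identity with $f\circ\tau_{1/R}$, where $f\in C_c^\infty$ and $n=\lfloor sR\rfloor$, and apply Lemma \ref{cons}. Only points $\tau_{1/R}g$ in a fixed compact set contribute. For $j\ge2$, $V_j$ has order at least $\eps$ and $\rho_j$ has order at least $1+\eps$. Hence
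\begin{equation}\label{approx}
F_R(f,s)-f(e)=\int_0^sF_R(Pf,u)\,du+O\big((1+s)R^{-\eps}\big).
\end{equation}

Let $\LIM$ be a mean on the bounded functions of $R$ that extends the limit at $+\infty$ and is invariant under all the maps $R\mapsto sR$. Such a mean exists by the Markov--Kakutani theorem. Define a finite measure $\mu$ by $\int f\,d\mu=\LIM F_R(f,1)$. Since $F_R(f\circ\tau_s,1)=F_{R/s}(f,s)$, we have $\LIM F_R(f,s)=\int f\,d\mu_s$.

By \eqref{approx} applied to $Pf$, for bounded $u,u'$,
$$|F_R(Pf,u)-F_R(Pf,u')|\le C|u-u'|+O(R^{-\eps}).$$
So the integral in \eqref{approx} is approximated by Riemann sums, uniformly for large $R$. We may therefore pass $\LIM$ through it, and this gives \eqref{eq}.

For $P^{\tp}$, repeat the argument with the transposed matrix function $g\mapsto\Psi(g^{-1})^{\tp}$, whose powers are also bounded. The second identity in \eqref{VW} now plays the role of the first, and $\check\sigma_k$ replaces $\sigma_k$.
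\end{proof}

\subsection{Finite measures and the Rockland condition}

The next proposition is the heart of the matter. It turns finiteness of the total variation into a spectral condition. We use the following theorem of Howe and Moore \cite[Sections 6--7]{HM}. \emph{The matrix coefficients of an irreducible unitary representation of a simply connected nilpotent Lie group tend to zero at infinity modulo the subgroup that acts by scalars.}

\begin{pro}\label{pro-rock}
Let $P$ be a non-degenerate left-invariant differential operator on $G$, homogeneous of degree $1$, that has a self-similar solution $\mu$. Then $d\pi(P)-\lambda$ is injective on smooth vectors for every $\lambda\ge0$ and every non-trivial irreducible unitary representation $\pi$ of $G$.
\end{pro}

\begin{proof}
Let $y\ne0$ be a homogeneous homomorphism from $G$ to $\bbr$. Write
$$e^{-i\xi y}Pe^{i\xi y}=\sum_{j=0}^m\xi^jP_j,\qquad P_m\ne0 .$$
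The operators $P_j$ are left-invariant, and $m\ge1$ because $P$ is non-degenerate.

\smallskip\noindent\emph{Step 1: $P_m$ is a constant.} Put $M_\xi(u)=\int e^{i\xi y}\,d\mu_{u\xi^{-m}}$, so that $|M_\xi|\le\|\mu\|$. For a bounded continuous $f$, dominated convergence gives $\int|f(\tau_sg)-f(e)|\,d|\mu|(g)\to0$ as $s\to0$. Apply \eqref{eq} to $e^{i\xi y}f$ at time $s=\theta\xi^{-m}$, and let $\xi\to+\infty$. We obtain, uniformly for $\theta\in(0,1]$,
\begin{equation}\label{step1}
f(e)\big(M_\xi(\theta)-1\big)=P_mf(e)\int_0^\theta M_\xi(u)\,du+o(1).
\end{equation}
Taking $f(e)=1$ shows that $|M_\xi(\theta)-1|\le C\theta+o(1)$. So for a small fixed $\theta$, the integral in \eqref{step1} has modulus at least $\theta/2$ when $\xi$ is large. It follows that $P_mf(e)=0$ whenever $f(e)=0$. By left invariance, $P_m$ is multiplication by a non-zero constant.

\smallskip\noindent\emph{Step 2: the restriction of $\mu$ to $\ker y$ is zero.} Let $f\in C_c^\infty(G)$ and $\chi\in C_c^\infty(0,\infty)$. By \eqref{eq},
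$$-\int\chi'(s)\int e^{i\xi y}f\,d\mu_s\,ds=\sum_{j=0}^m\xi^j\int\chi(s)\int e^{i\xi y}P_jf\,d\mu_s\,ds .$$
Divide by $\xi^m$ and use Step 1. This gives $\int\chi(s)\int e^{i\xi y}f\,d\mu_s\,ds=O(1/\xi)$. The average of $e^{i\xi y}$ over $\xi\in[1,T]$ tends pointwise to the indicator of $\ker y$ as $T\to\infty$. Hence
$$\int\chi(s)\int_{\ker y}f\circ\tau_s\,d\mu\,ds=0 .$$
The inner integral is continuous in $s$, so it vanishes at $s=1$. This holds for every $f$, which proves the claim.

\smallskip\noindent\emph{Step 3.} Suppose that $d\pi(P)v=\lambda v$ for a smooth unit vector $v$, with $\lambda\ge0$ and $\pi$ non-trivial. The function $f(g)=\langle\pi(g)v,v\rangle$ and all its left-invariant derivatives are bounded, and $Pf=\lambda f$. Multiplying by dilates of a cut-off function, we see that \eqref{eq} holds for $f$. Hence $\int f\,d\mu_s=e^{\lambda s}$. The left side is bounded, so $\lambda=0$ and
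\begin{equation}\label{one}
\int f(\tau_sg)\,d\mu(g)=1\qquad\text{for all }s>0 .
\end{equation}

Let $\mathfrak z$ be the ideal of those $X$ for which $d\pi(X)$ is a scalar, and write this scalar as $i\ell(X)$. The subgroup that acts by scalars is $\exp\mathfrak z$. Indeed, it is the preimage of the center of $G/\exp(\ker d\pi)$, and that center is connected.

For fixed $g$, the curve $p(r)=\tau_{r^{1/\eps}}g$ is a polynomial in $r$ with $p(0)=0$. If it is not contained in $\mathfrak z$, it tends to infinity modulo $\mathfrak z$, and $f(p(r))\to0$ by the Howe--Moore theorem. If it is contained in $\mathfrak z$, then $f(p(r))=e^{i\ell(p(r))}$. This has mean value zero unless the real polynomial $\ell(p(r))$ vanishes identically. Therefore
$$\lim_{T\to\infty}\frac1T\int_0^Tf(\tau_{r^{1/\eps}}g)\,dr=\mathbf 1_{\mathfrak h}(g),\qquad \mathfrak h=\bigcap_{s>0}\tau_s(\ker d\pi).$$
By \eqref{one} and dominated convergence, $\mu(\mathfrak h)=1$.

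But $\mathfrak h$ is a proper dilation-invariant ideal. The quotient by $\mathfrak h$ is graded and non-zero, so $\mathfrak h\subset\ker y$ for some homogeneous homomorphism $y\ne0$. This contradicts Step 2.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-stab}, except for sufficiency]
Fix a peripheral pair $(\pi,\lambda)$. Suppose that the hypothesis of Proposition \ref{pro-weights} fails for $\Phi_{\pi,\lambda}$, with $y=y_0+c_0t$ and $y_0$ a homomorphism on $N$. Then $(e^{i\xi y_0}\pi,\ e^{-i\xi c_0}\lambda)$ is a peripheral pair for all small $\xi$. Comparing eigenvalues if $c_0\ne0$, and determinants if $y_0\neq0$, we see that infinitely many of these pairs are distinct. This is excluded. So adapted weights with a non-degenerate principal part exist.

If $\Phi$ is stable, then $|\lambda|^n\le\|\Phin\|_1$ gives $|\lambda|=1$. The $n$-th power of $\Phi_{\pi,\lambda}$ is $\lambda^{-n}\pi(x)\otimes\Phin(x)$, so $\Phi_{\pi,\lambda}$ is stable too. If $P$ is non-degenerate, so is $P^{\tp}$. Propositions \ref{pro-limit} and \ref{pro-rock} now give the Rockland condition.
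\end{proof}

\section{Bounds on convolution powers}\label{sec-bounds}

\subsection{A parametrix}

In this subsection, $\Phi$ is as in Section \ref{sec-pp} and its principal part satisfies the Rockland condition.

We need two results about a homogeneous left-invariant differential operator on a graded group. The first is due to Helffer and Nourrigat \cite{HN}. \emph{If the operator is injective on the smooth vectors of every non-trivial irreducible unitary representation, it is hypoelliptic.} The second is due to Folland \cite[Theorem 2.1]{Fo}. \emph{If the operator and its transpose are hypoelliptic, and its degree $a$ lies strictly between $0$ and the homogeneous dimension $Q'$, it has a fundamental solution that is smooth off the origin and homogeneous of degree $a-Q'$.}

\begin{lem}\label{fund}
There is a function $E\in C^\infty(G\setminus\{e\})$, homogeneous of degree $-D$ and vanishing for $t\le0$, such that $\int E\,Pf=-f(e)$ for all $f\in C_c^\infty(G)$.
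\end{lem}

\begin{proof}
Add a variable $s$ of weight $1/2$, and consider $\mathcal P=P^{\tp}+\partial_s^2$ on $G\times\bbr$. In the representation $\pi\otimes e^{i\xi s}$ it acts as $d\pi(P^{\tp})-\xi^2$, and its transpose acts as $d\pi(P)-\xi^2$. So both operators are hypoelliptic. Hence there is $F$, smooth off the origin and homogeneous of degree $\frac12-Q$, with $\mathcal PF=-\delta$.

By \eqref{Pt}, the operator $U=2t\partial_s+s$ commutes with $\mathcal P$. Also $U\delta=0$. So $\mathcal P(UF)=0$ and $UF$ is smooth. As $UF$ is homogeneous of degree $-D<0$, it is zero. Thus $F(g,s)=F(g,0)e^{-s^2/4t}$ for $t\ne0$. But $F$ tends to $0$ at infinity, so $F=0$ for $t<0$.

Put $E(g)=\int F(g,s)\,ds$. For $g$ in a compact set not containing $e$, $F$ and its $g$-derivatives are $O(|s|^{1-2Q})$ as $s\to\infty$, and $Q>1$. So $E$ is smooth off $e$ and homogeneous of degree $1-Q=-D$. The function $\int|F|\,ds$ has the same homogeneity, so it is locally integrable. To finish, test $\mathcal PF=-\delta$ against $f(g)\chi(s/T)$, where $\chi$ is a cut-off equal to $1$ near $0$, and let $T\to\infty$.
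\end{proof}

Since $E$ is homogeneous and vanishes to infinite order on $\{t=0\}\setminus\{e\}$, its restriction to $\{t=1\}$ is a Schwartz function. For the same reason,
\begin{equation}\label{Ebound}
|E(g)|\le C\,t(g)\,|g|^{-Q}\qquad\text{for }t(g)>0 .
\end{equation}
Define $K$ on $\Lambda$ by $K=\kappa E$ where $t\ge1$, and $K=0$ elsewhere. Summing \eqref{Ebound} over dyadic shells with the help of \eqref{count}, we get, for $n,T\ge1$,
\begin{equation}\label{Kbound}
\|K_n\|_1\le C,\qquad\|K_n\|_\infty\le Cn^{-D},\qquad\sum_{t(g)=n,\ |g|>Tn}|K(g)|\le C/T .
\end{equation}
Functions on $\Lambda_+$ with summable slices can be convolved freely. They are formal power series in time with coefficients in $\ell^1(\Gamma)$.

\begin{pro}\label{param}
The row $u=K*W*(\delta I-\Psi)$ satisfies
$$\|u(g)\|\le C(1+|g|)^{-Q-\eps},\qquad \sum_g u(g)=(1,0,\dots,0).$$
In particular, $u$ is summable.
\end{pro}

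\begin{proof}
By \eqref{VW}, $u=-(K*\sigma_k,\ K*\rho')$. Let $R=|g|$ be large. By homogeneity and Lemma \ref{cons} on the unit sphere,
\begin{align*}
K*\sigma_k(g)&=\kappa R^{-D}\sum_h\check\sigma_k(h)E(\tau_{1/R}g\circ_R\tau_{1/R}h)\\
&=\kappa R^{-Q}\big(P^{\tp}E(\tau_{1/R}g)+O(R^{-\eps})\big).
\end{align*}
Since $P^{\tp}E=0$ off the origin, this is $O(R^{-Q-\eps})$. The same bound holds for $K*\rho'$, because $\rho'$ has order at least $1+\eps$. Summability follows from \eqref{count}.

Let $\eta\in C_c^\infty(\fm)$ be equal to $1$ near $e$. Lemma \ref{cons} gives
$$\sum_g(K*\sigma_k)(g)\,\eta(\tau_{1/R}g)=\frac1R\sum_{|g|\le CR}K(g)\big(P\eta(\tau_{1/R}g)+O(R^{-\eps})\big).$$
The error tends to $0$, because $\sum_{|g|\le CR}|K(g)|=O(R)$. The main term is a Riemann sum for the continuous, compactly supported function $E\,P\eta$. By \eqref{riemann} it tends to $\int E\,P\eta=-1$. With $\rho'$ in place of $\sigma_k$ there is only the error term.
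\end{proof}

\subsection{Stability}\label{sec-suff}

Hulanicki \cite{Hu} proved that $\ell^1(\Gamma)$ is a symmetric Banach $*$-algebra when $\Gamma$ is nilpotent. In such an algebra, every maximal left ideal is the left kernel of a pure state \cite[Section 4.7]{Ri}. So we have the following form of Wiener's lemma. \emph{Every simple $\ell^1(\Gamma)$-module is isomorphic to a submodule of an irreducible unitary representation of $\Gamma$.}

\begin{proof}[Proof of sufficiency in Theorem \ref{th-stab}]
Let $\cA=\ell^1(\Lambda_+)$. Given a unitary representation $\pi$ of $\Gamma$ and $|z|\le1$, let $F\in\cA$ act by $\sum F(x,n)z^n\pi(x)$. A row $U\in\cA^q$ then maps a $q$-tuple of vectors $v=(v_j)$ to the vector $U\cdot v=\sum U_jv_j$.

Fix a peripheral pair $(\pi,\lambda)$, with $m=\dim\pi$ and eigenvector $v\in\bbc^m\otimes\bbc^q$. Apply Proposition \ref{param} to $\Phi_{\pi,\lambda}$. We obtain a row $F$ of length $mq$, with slices bounded in $\ell^1(\Gamma)$, such that $u=F*(\delta I-\Psi_{\pi,\lambda})$ is summable and $(\sum u)v\ne0$. Put
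$$\tilde F(x,n)=\lambda^nF(x,n)\,(\pi(x)^{-1}\otimes I),$$
and define $\tilde u$ from $u$ in the same way. Split each of them into $m$ rows $\tilde F_i,\tilde u_i$ of length $q$. A direct computation gives $\tilde u_i=\tilde F_i*(\delta I-\Psi)$. For the action given by $\pi$ and $z=1/\lambda$, the sum over $i$ of the $i$-th coordinate of $\tilde u_i\cdot v$ equals $(\sum u)v$. So $\tilde u_i\cdot v\ne0$ for some $i$.

Doing this for every peripheral pair, we get finitely many rows $F^l$ with bounded slices and with the following properties. Each $u^l=F^l*(\delta I-\Psi)$ belongs to $\cA^q$, and no peripheral eigenvector is killed by all the $u^l$.

We claim that the $u^l$ and the rows of $\delta I-\Psi$ generate the left $\cA$-module $\cA^q$. If not, they lie in a maximal submodule. The quotient is a simple $\cA$-module, so it is the quotient of $\cA$ by a closed left ideal. By Schur's lemma and the Gelfand--Mazur theorem, the central element $\delta_{(e,1)}$ acts on it by a scalar $z$, and $|z|\le1$. The quotient is therefore simple over $\ell^1(\Gamma)$, and it embeds in an irreducible unitary representation $\pi$. The images of the $q$ unit rows form a tuple $v\ne0$ with
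$$v=z\,\pi(\Phi)v,\qquad u^l\cdot v=0\quad\text{for all }l .$$
So $(\pi,1/z)$ is a peripheral pair whose eigenvector is killed by all the $u^l$. This contradiction proves the claim.

Hence there are a matrix $A$ and columns $B^l$, with entries in $\cA$, such that
\begin{equation}\label{bezout}
\delta I=A*(\delta I-\Psi)+\sum_lB^l*u^l .
\end{equation}
Multiply on the right by $\mathbf G=\sum_{n\ge0}\Psi^{(n)}$, the formal inverse of $\delta I-\Psi$. We find that $\mathbf G=A+\sum_lB^l*F^l$. The slices of $\mathbf G$ are the powers $\Phin$, so
\[\|\Phin\|_1\le\|A\|_1+\sum_l\|B^l\|_1\sup_m\|F^l_m\|_1 .\qedhere\]
\end{proof}

\subsection{A local limit theorem}\label{sec-llt}

In this subsection and the next, we assume the following.
\begin{itemize}
\item[(H)] The only peripheral pair of $\Phi$ consists of the trivial representation and the algebraically simple eigenvalue $1$. The principal part satisfies the Rockland condition for the given weights.
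\end{itemize}
Let $\Pi$ be the spectral projection of $\sum\Phi$ for the eigenvalue $1$.

\begin{theo}\label{th-llt}
Under {\em (H)}, $\ \|\Phin-K_n\Pi\|_1+n^D\|\Phin-K_n\Pi\|_\infty\to0$.
\end{theo}

\begin{proof}
We first record that, for fixed $h,h'\in\Lambda$,
\begin{equation}\label{transl}
\|(\delta_h*K*\delta_{h'}-K)_n\|_1+n^D\|(\delta_h*K*\delta_{h'}-K)_n\|_\infty\to0 .
\end{equation}
On the part $|g|\le Tn$ of the slice $t=n$, the points $\tau_{1/n}(h^{-1}gh'^{-1})$ and $\tau_{1/n}g$ are uniformly close. There we use the continuity of $E$ and \eqref{count}. By \eqref{Ebound} and \eqref{Kbound}, the rest of the slice contributes $O(1/T)$.

Now \eqref{bezout} holds with a single term $B*u$, where $u$ is as in Proposition \ref{param}. Approximate $A$ and $B$ by finitely supported $A'$ and $B'$, so that
\begin{equation}\label{r}
A'*(\delta I-\Psi)+B'*u=\delta I-r,\qquad\|r\|_1\le\tfrac18 .
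\end{equation}
By Proposition \ref{param}, $\|r_n\|_\infty\le C(1+n)^{-Q-\eps}$. In a product of $j$ factors with total time $n$, some factor has time at least $n/j$. Therefore
$$\|(r^{(j)})_n\|_\infty\le Cj^{Q+1+\eps}8^{-j}(1+n)^{-Q-\eps}.$$
Multiply \eqref{r} on the left by $\sum_jr^{(j)}$. This shows that in \eqref{bezout} we can choose $A$ and $B$ with $\|A_n\|_\infty+\|B_n\|_\infty\le C(1+n)^{-Q-\eps}$.

Sum \eqref{bezout} over $\Lambda_+$ and apply the result to the first basis vector $e_1$. This gives $\sum B=e_1$. Since $\sum W=(1,0,\dots,0)$, we have $(\sum B)(\sum W)=\Pi$. Now
$$\mathbf G=A+\sum_{h,h'}B(h)W(h')\;\delta_h*K*\delta_{h'} .$$
The $\ell^1$ statement follows from \eqref{Kbound}, \eqref{transl} and dominated convergence.

For the uniform statement, consider the slice $n$. The term $A$ and the terms with $t(h)>n/2$ contribute at most $Cn\cdot n^{-Q-\eps}=Cn^{-D-\eps}$, by the first bound in \eqref{Kbound}. Each of the other terms is at most $C\|B(h)\|n^{-D}$, so dominated convergence applies again.
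\end{proof}

\subsection{Generalized Gaussian bounds}

Let $\ell_R(g)$ be the least number of elements of $B_R$ whose product in $M$ is $g$.

\begin{theo}\label{th-gauss}
Under {\em (H)}, there are positive constants $\theta,\gamma,R_0,C,c$ such that, for all $n\ge1$ and $R\ge R_0$,
\begin{equation}\label{weighted}
\sum_x\|\Phin(x)\|\,e^{\theta\ell_R(x,n)}\le Ce^{\gamma n/R}.
\end{equation}
Moreover, for all $x\in\Gamma$ and $n\ge1$,
\begin{equation}\label{pointwise}
\|\Phin(x)\|\le Cn^{-D}\exp\left(-c\,\big(|(x,n)|/n\big)^{1/(\nu-1)}\right).
\end{equation}
\end{theo}

\begin{proof}
Keep $A',B',r$ from \eqref{r}, and a cut-off $\eta$ equal to $1$ near $e$. Put $K^R=(\eta\circ\tau_{1/R})K$ and $u^R=K^R*W*(\delta I-\Psi)$. Then
\begin{equation}\label{rR}
(A'+B'*K^R*W)*(\delta I-\Psi)=\delta I-r^R,\qquad r^R=r+B'*(u-u^R).
\end{equation}
For large $R$, the functions $u^R$, $r^R$ and $A'+B'*K^R*W$ are supported in $B_{C_0R}$, with $C_0$ independent of $R$.

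On $B_{C_0R}$, Lemma \ref{cons} applied to the smooth function $(1-\eta)E$ gives $\|u(g)-u^R(g)\|\le CR^{-Q}$. Outside this ball $u-u^R=u$, and its total mass there is $O(R^{-\eps})$. Using \eqref{count} on each slice, we obtain
$$\sum_g\|u(g)-u^R(g)\|e^{-\gamma t(g)/R}\le\frac CR\sum_{n\ge0}e^{-\gamma n/R}+CR^{-\eps}\le C\Big(\frac1\gamma+R^{-\eps}\Big).$$
Fix $\gamma$ and $R_0$ so large that $\sum_g\|r^R(g)\|e^{-\gamma t(g)/R}\le1/4$ for all $R\ge R_0$.

There is an integer $m$, independent of $R$, such that $g/m\in B_R$ whenever $g\in B_{C_0R}$. So $\ell_R\le m$ on $B_{C_0R}$. Choose $\theta$ with $e^{\theta m}\le2$. The weight $\omega=\exp(\theta\ell_R-\gamma t/R)$ is submultiplicative, and $r^R$ has norm at most $1/2$ in $\ell^1(\Lambda_+,\omega)$. By \eqref{rR},
$$\mathbf G=\Big(\sum_{j\ge0}(r^R)^{(j)}\Big)*(A'+B'*K^R*W).$$
The first factor has $\omega$-norm at most $2$. By \eqref{Kbound}, each slice of the second has $\omega$-norm at most $C$. This proves \eqref{weighted}.

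For $n\ge2$, write $\Psi^{(n)}=\Psi^{(n_1)}*\Psi^{(n_2)}$ with $n_1,n_2\ge n/3$. If $g=(x,n)=g_1g_2$, one of the factors has $\ell_R(g_i)\ge\ell_R(g)/2$. Use \eqref{weighted} for that factor and Theorem \ref{th-llt} for the other. This gives
\begin{equation}\label{chain}
\|\Phin(x)\|\le Cn^{-D}\exp\big(\gamma n/R-\theta\ell_R(g)/2\big).
\end{equation}

It remains to choose $R$. By the Campbell--Hausdorff formula, a product of $m$ elements of $B_R$, $R\ge1$, is a combination of their iterated brackets. The brackets of length $j$ have total coefficient $O(m^j)$. By \eqref{W}, the coordinate $x_i$ of such a bracket is $O(R^{w_i})$, and it vanishes unless $j\le\nu w_i$. So the product lies in $B_{Cm^\nu R}$. Consequently $\ell_R(g)\ge c\,(|g|/R)^{1/\nu}$, and $|g|\le Cn^\nu$ on the support of $\Psi^{(n)}$.

For $g$ in this support, take $R=n/p$ with $p=c_1(|g|/n)^{1/(\nu-1)}$. If $c_1$ is small, then $R\ge R_0$. Also $(|g|/R)^{1/\nu}=c_1^{-(\nu-1)/\nu}p$. So for $c_1$ small enough, the exponent in \eqref{chain} is at most $-p$. This is \eqref{pointwise}.
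\end{proof}

\subsection{Groups of polynomial growth}\label{sec-poly}

Let $\Gamma$, $\Gamma_0$ and $s_1=e,\dots,s_q$ be as in the introduction. To a function $\phi$ on $\Gamma$, associate the matrix valued function
$$\Phi_{ij}(x)=\phi(s_i^{-1}xs_j),\qquad x\in\Gamma_0 .$$
This correspondence respects convolution, and $\sum_{x,j}|\Phi_{ij}(x)|=\|\phi\|_1$ for each $i$. So $\phi$ is stable if and only if $\Phi$ is. By definition, $\phi$ is of Rockland type if $\Phi$ is.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\pi$ be an irreducible unitary representation of $\Gamma_0$. Then $\pi(\Phi)$ is the image of $\phi$ in the representation of $\Gamma$ induced from $\pi$. The induced representation is a finite sum of irreducible ones. It contains the trivial representation only if $\pi$ is trivial, and then exactly once. So, by \eqref{aper}, the only peripheral pair of $\Phi$ is the trivial one, and the eigenvalue $1$ is algebraically simple. All the entries of $\Pi$ equal $1/q$.

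The equivalence of (1) and (2) is now Theorem \ref{th-stab}. For $x\in\Gamma_0$ we have $\phin(xs_j)=\Phin_{1j}(x)$ and $|(x,n)|/n=\max(1,\|x\|_n)$. So Theorem \ref{th-gauss} shows that (2) implies (3), and (3) implies (1) by \eqref{count}.

Theorem \ref{th-llt} gives \eqref{llt}, with $H$ the restriction of $(\kappa/q)E$ to $\{t=1\}$. This function is non-zero because $\sum\phin=1$. That $\nu$ is even was noted after \eqref{Pt}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Suppose that $\phi$ is aperiodic and of Rockland type. Then it is stable. Right translation by $x$ permutes the cosets $\Gamma_0s_j$, and acts on each by a fixed right translation of $\Gamma_0$. So $\|\phin*(\delta_x-\delta)\|_1\to0$ by Theorem \ref{th-llt} and \eqref{transl}.

Conversely, suppose that $\phi$ is stable and that these norms tend to $0$. If $\pi$ is non-trivial and irreducible, the ranges of the operators $\pi(x)-I$ span a dense subspace. The uniformly bounded operators $\pi(\phi)^n$ tend to $0$ on that subspace, hence everywhere. So $\phi$ is aperiodic, and Theorem \ref{main} applies.
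\end{proof}

\section{Applications and history}\label{sec-hist}

\subsection{Random walks}

Let $\phi$ be a finitely supported probability measure whose support contains $e$ and generates $\Gamma$. By strict convexity of Hilbert space, $\phi$ is aperiodic. Theorem \ref{main} then yields a Gaussian upper bound and a local limit theorem, with or without drift. Results of this type for probability measures are due to Hebisch and Saloff-Coste \cite{HSC} in the symmetric case and to Alexopoulos \cite{Alex} in the centered case. Limit theorems with drift on nilpotent groups were obtained by Raugi \cite{Ra} and by B\'enard and Breuillard \cite{BB}.

The use of a filtration adapted to the drift, with one extra dimension for time, comes from these last works. For a probability measure, the filtration can be read off from the support and the mean. Without positivity, cancellations among the moments determine it, which is why Proposition \ref{pro-weights} is needed.

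\subsection{Difference schemes}

For a one-step difference scheme with constant coefficients, stability in our sense is stability in the maximum norm. This was the motivation for \cite{Th}. Schreiber \cite{Sc} studied measures with bounded powers on abelian groups. He showed that the problem can be localized near the points where the Fourier transform has modulus one. Identity \eqref{bezout} is a non-commutative substitute for that localization.

On $\bbz^d$, Randles and Saloff-Coste \cite{RSC} proved stability, local limit theorems and pointwise bounds when the logarithm of $\hat\phi$ has a ``positive homogeneous'' principal part. Our condition takes this form when $G$ is abelian. Sharper pointwise bounds, which allow several maxima, are due to Coulombel and Faye \cite{CF} on $\bbz$ and to Alves, Randles and Valdovinos \cite{ARV} on $\bbz^d$. All these works concern commutative groups and assume the form of the expansion.

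\subsection{Rockland operators}

The criterion of \cite{HN} was conjectured by Rockland \cite{Ro}, who proved it on the Heisenberg group. The exceptional odd integers in \eqref{heis} are those found by Folland and Stein \cite{FS} for the operators $\mathcal L+i\alpha Z$. The passage to a graded group at large scales is used in \cite{NRS}. Gaussian bounds for higher order operators on Lie groups that satisfy a G\aa rding inequality are in \cite{AER,ER}.

Several classical devices appear in the proofs above. Step 2 of Proposition \ref{pro-rock} is Wiener's method for detecting atoms by mean values. Adding a variable to handle the parameter $\lambda$ is Agmon's trick. Section \ref{sec-bounds} combines Levi's parametrix method with exponential weights in the manner of Davies.

\subsection{What remains}

Theorem \ref{th-stab} does not cover multiple peripheral eigenvalues, infinite families of peripheral pairs, or peripheral eigenvalues in infinite dimensional representations. We have no criterion in those cases.

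On an arbitrary finitely generated group, stability and aperiodicity pass to quotients. So Theorem \ref{main} gives a necessary condition for each infinite quotient of polynomial growth. The proof of sufficiency stops at polynomial growth for a definite reason. Omland \cite{Om} has shown that $\ell^1(\Gamma)$ is symmetric for no other finitely generated group.

\end{document}
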